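\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,d}
\newcommand{\wh}{\widehat}

\title[Uniqueness and nondegeneracy for anisotropic equations]{Uniqueness and nondegeneracy of positive solutions for anisotropic fractional Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider $Lu+\lambda u=u^p$ in $\mathbb R^N$, where $-L$ generates a
symmetric L\'evy process and $L$ is homogeneous under a possibly
anisotropic group of dilations. The operator need not have an axis or a
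hyperplane of symmetry. It may be any nondegenerate symmetric stable
operator, or a sum of fractional Laplacians of different orders in
different variables. For every subcritical integer $p\ge2$ we prove that
there is exactly one positive solution of finite energy up to
translations, that it is nondegenerate, and that it has Morse index one.
The result covers the solitary waves of the
Benjamin--Ono--Zakharov--Kuznetsov equation and of the cubic half-wave
Schr\"odinger equation. The proof compares functions $U$ and $u$ through
the positive definiteness of the kernel $U(x-y)u(x+y)$, in the spirit of
Ginibre's correlation inequalities. It uses no moving planes, extension
problem or continuation. For $L=|D_x|^{2s_1}+|D_y|^{2s_2}$ in the plane,
a second correlation inequality gives uniqueness and nondegeneracy of
ground states for every real subcritical $p\ge2$.
\end{abstract}
\maketitle
\tableofcontents

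\section{Introduction}\label{sec:intro}

This paper concerns the equation
\begin{equation}\label{eq:main}
 Lu+\lambda u=u^p\quad\text{in }\R^N,\qquad u\in H,\qquad u>0,
\end{equation}
where $\lambda>0$, $L$ is an operator of fractional type which need not
commute with rotations, and $H$ is its energy space. Solutions are the
profiles of the standing waves $e^{i\lambda t}u$ of
$i\partial_t\psi=L\psi-|\psi|^{p-1}\psi$, and of the travelling waves
$u(x-\lambda te_1)$ of $\partial_tv=\partial_1(Lv-v^p)$. For
$L=|D_x|-\partial_y^2$ in $\R^2$, the first of these is the half-wave
Schr\"odinger equation \cite{Xu,BIK}. The second, with $p=2$, is the
Benjamin--Ono--Zakharov--Kuznetsov equation, a model of electromigration
in thin conductors \cite{JCMS,EPB}. Further examples are the general
stable operators of \cite{RS}. A fine description of the dynamics near
such a wave requires two facts: that the profile is unique, and that the
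linearized operator has no kernel beyond the one forced by translations.

For $L=-\Delta$, uniqueness is Kwong's theorem \cite{Kw}. For
$L=(-\Delta)^s$, Amick and Toland \cite{AT} treated $N=1$, $s=1/2$,
$p=2$. Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre
\cite{FLS} proved uniqueness and nondegeneracy of ground states. The
corresponding question for all positive solutions was raised in
\cite{Fr}. On the line it was answered for $p=2$ by Fall and Weth
\cite{FW}. Jiang, Zeng and Zhou \cite{JZZ} answered it for a class of
nonlinearities which contains a range of powers, by showing that the
action is convex along certain interpolations of symmetric decreasing
functions. Related recent results concern mixed local and nonlocal
operators on the line \cite{SZZ}, the Choquard equation \cite{FLZ} and
the Hardy--Littlewood--Sobolev inequality \cite{Lu}. In all these works
the solutions depend on a single variable, $x$ or $|x|$.

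For anisotropic $L$ this reduction is impossible, and much less is
known. Existence and qualitative properties of ground states for
$|D_x|-\partial_y^2$ are studied in \cite{EPB,BIK}. The closest result
to ours is due to Gou, Hajaiej and Stefanov \cite{GHS}. For
$|D_x|^{2s}-\partial_y^2$ they proved uniqueness of ground states under
a nondegeneracy assumption, which they removed for $s$ close to $1$. To
our knowledge, uniqueness and nondegeneracy have remained open for the
physical value $s=1/2$, even among ground states. A general stable
operator has no hyperplane of symmetry, so the method of moving planes
does not apply to it. Evenness of ground states can be obtained by
rearrangement in Fourier space \cite{BLS}, but that argument says
nothing about other positive solutions.

Our aim is to settle symmetry, uniqueness and nondegeneracy for all
these operators at once, and for all positive solutions, when $p$ is an
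integer. For the planar models we also treat ground states with real
exponents $p\ge2$.

\medskip
\noindent\textit{Hypotheses.}
The operator $L$ is the Fourier multiplier with symbol
\begin{equation}\label{eq:L1}\tag{L1}
 m(\xi)=A\xi\cdot\xi+\int_{\R^N}(1-\cos z\cdot\xi)\dd\nu(z),
\end{equation}
where $A$ is a nonnegative symmetric matrix and $\nu$ is a nonnegative
measure with $\int\min\{1,|z|^2\}\dd\nu<\infty$. We assume that, for some
$s_1,\dots,s_N\in(0,1]$,
\begin{equation}\label{eq:L2}\tag{L2}
 m(\xi)>0\quad(\xi\ne0),\qquad m(\delta_\tau\xi)=\tau m(\xi)\quad(\tau>0),
 \qquad \delta_\tau=\operatorname{diag}\bigl(\tau^{1/(2s_j)}\bigr).
\end{equation}
The exponent is subcritical:
\begin{equation}\label{eq:P}\tag{P}
 p\ge2,\qquad (p-1)d<p+1,\qquad\text{where } d=\sum_{j=1}^N\frac1{2s_j}.
\end{equation}
If $s_j=s$ for all $j$, the second inequality reads $(N-2s)p<N+2s$. The
map $u\mapsto\lambda^{1/(p-1)}u\circ\delta_\lambda$ carries solutions for
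$\lambda=1$ bijectively to solutions for $\lambda$, so from now on
$\lambda=1$. The space $H$ consists of the $u\in L^2(\R^N)$ with
\begin{equation*}
 \|u\|_H^2=(2\pi)^{-N}\int(1+m)|\wh u|^2\dd\xi<\infty.
\end{equation*}
A \emph{positive solution} is a nonzero weak solution $u\ge0$ in $H$. It
is a \emph{ground state} if it maximizes $J(u)=\|u\|_{p+1}/\|u\|_H$.

\medskip
Our first result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:L1}, \eqref{eq:L2} and \eqref{eq:P}, and let $p$ be an
integer. Then \eqref{eq:main} has an even positive solution $Q$ with
$\wh Q>0$, and every positive solution equals $Q(\cdot-x_0)$ for some
$x_0\in\R^N$. In particular, every positive solution is a ground state.
\end{theorem}

No symmetry, minimality or bound on the Morse index is imposed on the
solutions. Their evenness is part of the conclusion.

For a positive solution $u$, let $L_u=L+1-pu^{p-1}$. This operator is
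self-adjoint in $L^2(\R^N)$ on the domain of $L$.

\begin{theorem}\label{thm:nondeg}
Under the hypotheses of Theorem~\ref{thm:main}, $L_Q$ has Morse index
one and
\begin{equation*}
 \ker L_Q=\operatorname{span}\{\partial_1Q,\dots,\partial_NQ\}.
\end{equation*}
\end{theorem}

Since $|t|^{2s}=c_s\int_0^\infty(1-\cos rt)r^{-1-2s}\dd r$ for $0<s<1$,
the following symbols satisfy \eqref{eq:L1} and \eqref{eq:L2}.

\begin{corollary}\label{cor:examples}
Let $p\ge2$ be an integer. Positive solutions of \eqref{eq:main} are
unique up to translations, nondegenerate and of Morse index one in each
of the following cases.
\begin{enumerate}
\item[(i)] $L=|D_x|-\partial_y^2$ in $\R^2$ and $p\in\{2,3,4\}$.
\item[(ii)] $m(\xi)=\int_{\mathbb S^{N-1}}|\xi\cdot\theta|^{2s}\dd\sigma(\theta)$
and $(N-2s)p<N+2s$, where $0<s\le1$ and $\sigma$ is any finite
nonnegative measure which is not supported in a hyperplane through the
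origin.
\item[(iii)] $L=\sum_{k=1}^n(-\Delta_{x_k})^{\sigma_k}$ in
$\R^{N_1}\times\dots\times\R^{N_n}$, where $0<\sigma_k\le1$ and
$(p-1)\sum_kN_k/(2\sigma_k)<p+1$.
\end{enumerate}
\end{corollary}

\begin{remark}[Optimizers and prescribed $L^2$ norm]
By Lemma~\ref{lem:ground} below, the complex-valued optimizers of
$\|u\|_{p+1}\le C\|u\|_H$ are exactly the nonzero multiples of translates
of $Q$. The solution for a general $\lambda$ has squared $L^2$ norm
$\lambda^{2/(p-1)-d}\|Q\|_2^2$. Hence, if $p\ne1+2/d$, the $L^2$ norm of
a positive solution determines $\lambda>0$, and it determines the
solution up to translations.
\end{remark}

The integrality of $p$ is essential to our proof of
Theorem~\ref{thm:main}. For the planar models we can remove it at the
level of ground states.

\begin{theorem}\label{thm:real}
Let $L=|D_x|^{2s_1}+|D_y|^{2s_2}$ in $\R^2$ with $s_1,s_2\in(0,1]$, and
let $p$ be any real number satisfying \eqref{eq:P}. Then the ground state
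$Q$ is unique up to translations, and
$\ker L_Q=\operatorname{span}\{\partial_xQ,\partial_yQ\}$.
\end{theorem}

For $p\ge2$ this makes the uniqueness result of \cite{GHS}
unconditional. For $L=|D_x|-\partial_y^2$ it covers $2\le p<5$.

\medskip
The proof of Theorem~\ref{thm:main} rests on one definition. We say that
$U$ \emph{dominates} $u$ if the kernel $U(x-y)u(x+y)$ is positive
semidefinite. This relation is preserved by integer powers, by Schur's
theorem. It is also preserved by $(L+1)^{-1}$, by Schur's theorem on the
Fourier side. From this we construct, for any two positive solutions, a
third one which dominates both. Domination gives an inequality between
two autocorrelation functions, and the Pohozaev identity forces equality.
It follows that a solution can dominate only its own translates.

The variables $x\pm y$ and the factorization of sums of cosines come from
Ginibre's inequalities for ferromagnets \cite{Gi}, in the form with phases
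due to Messager, Miracle-Sol\'e and Pfister \cite{MMP}. The principle that
two ordered states with a common correlation must coincide goes back to
Lebowitz \cite{Le}. Our treatment of odd functions in
Theorem~\ref{thm:nondeg} is an infinitesimal form of the Fourier
rearrangement of \cite{BLS}. Theorem~\ref{thm:real} follows the scheme of
\cite{FL,FLS}, namely nondegeneracy followed by continuation. Their
oscillation theorem is replaced by a correlation inequality for stable
processes, based on the FKG theorem \cite{FKG}. A covariance inequality
for indicator functions of balls plays a comparable role for the radial
problem in \cite{FLZ}.

\smallskip
\noindent\textit{Organization of the paper.}
Section~\ref{sec:prelim} lists the basic properties of solutions.
Domination is introduced in Section~\ref{sec:dom}, and the dominating
solution is constructed in Section~\ref{sec:upper}.
Theorems~\ref{thm:main}, \ref{thm:nondeg} and~\ref{thm:real} are proved in
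Sections~\ref{sec:proof}, \ref{sec:nondeg} and~\ref{sec:real}.
Section~\ref{sec:further} describes what remains open.
Appendix~\ref{app:corr} proves the correlation inequality used in
Section~\ref{sec:real}, and Appendix~\ref{app:prelim} proves the lemmas of
Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

We write $\wh v(\xi)=\int e^{-ix\cdot\xi}v(x)\dd x$. The scalar products of
$L^2$ and $H$ are $\langle\cdot,\cdot\rangle$ and
$\langle\cdot,\cdot\rangle_H$, the usual Sobolev spaces are $H^\sigma$, and
$C_0$ is the space of continuous functions vanishing at infinity. Functions
of $x$ are real unless stated otherwise. The generator of the dilations is
$\mathcal D=\sum_j(2s_j)^{-1}x_j\partial_j$. We define $h_t$ and $G$ by
\begin{equation*}
 \wh{h_t}=e^{-tm},\qquad G=\int_0^\infty e^{-t}h_t\dd t,\qquad
 \text{so that}\quad \wh G=\frac1{1+m}.
\end{equation*}
In this section \eqref{eq:L1}, \eqref{eq:L2} and \eqref{eq:P} are assumed,
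and $p$ need not be an integer. The three lemmas are proved by standard
methods in Appendix~\ref{app:prelim}.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item[(i)] $h_t$ and $G$ are even probability densities, $h_t$ is bounded,
and $G>0$ everywhere. Convolution with $G$ maps $L^r$ to $L^q$ if
$0\le1/r-1/q<1/d$.
\item[(ii)] $H$ embeds compactly in $L^2_{\rm loc}$, and continuously in
$L^q$ if $q\ge2$ and $d(1-2/q)<1$. This includes some $q>p+1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:solutions}
Let $u$ be a positive solution.
\begin{enumerate}
\item[(i)] $u=G*u^p>0$, $u\in L^1\cap H^2$, and $u,\partial_ju\in C_0$. If
$p$ is an integer, then $\wh u\in L^1$.
\item[(ii)] $\partial_ju$ and $\mathcal Du$ belong to the domain of $L$, and
\begin{equation*}
 L_u\partial_ju=0,\qquad L_uu=-(p-1)u^p,\qquad L_u\mathcal Du=u^p-u.
\end{equation*}
In particular, $\ker L_u$ is orthogonal in $L^2$ to both $u$ and $u^p$.
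\item[(iii)] The Pohozaev identity holds:
\begin{equation}\label{eq:poh}
 \frac{\|u\|_2^2}{\|u\|_H^2}=1-\frac{(p-1)d}{p+1}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:ground}
A ground state exists, and every complex-valued maximizer of $J$ is a
constant multiple of one. Every ground state $Q$ satisfies
\begin{equation}\label{eq:second}
 p\int Q^{p-1}\phi^2\dd x\le\|\phi\|_H^2
 \qquad\text{whenever }\langle\phi,Q\rangle_H=0,
\end{equation}
and $L_Q$ has Morse index one.
\end{lemma}

\section{Kernels of positive type and domination}\label{sec:dom}

In Sections~\ref{sec:dom}--\ref{sec:nondeg} we assume the hypotheses of
Theorem~\ref{thm:main}. For a complex kernel
$K\in L^1_{\rm loc}(\R^N\times\R^N)$ we write $K\succeq0$ if
\begin{equation*}
 \iint K(x,y)\varphi(x)\overline{\varphi(y)}\dd x\dd y\ge0
 \qquad\text{for all }\varphi\in C_c(\R^N;\mathbb C).
\end{equation*}
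By approximation the inequality extends to all bounded continuous
$\varphi$ if $K\in L^1$, to $\varphi\in L^2$ if $K\in L^2$, and to
$\varphi\in L^1$ if $K$ is bounded. For continuous $K$ it means that all
matrices $(K(x_i,x_j))$ are positive semidefinite.

\begin{lemma}\label{lem:psd}
\begin{enumerate}
\item[(i)] The property $K\succeq0$ is preserved by complex conjugation, by
limits in $L^1_{\rm loc}$, and by weak limits in $L^2$.
\item[(ii)] If $K_j\succeq0$, $K_j\in L^{r_j}_{\rm loc}$ and
$\sum_{j=1}^n1/r_j\le1$, then $K_1\cdots K_n\succeq0$. If $K\succeq0$ is
continuous, then $e^K\succeq0$.
\item[(iii)] Let $K$ belong to $L^1$ or to $L^2$, and put
$\widetilde K(\xi,\eta)=\iint K(x,y)e^{-ix\cdot\xi+iy\cdot\eta}\dd x\dd y$.
Then $K\succeq0$ if and only if $\widetilde K\succeq0$.
\item[(iv)] If $K\in L^1$ and $K\succeq0$, then for every $z\in\R^N$,
\begin{equation}\label{eq:cos}
 \iint K(x,y)\bigl[\cos z\cdot(x-y)-\cos z\cdot(x+y)\bigr]\dd x\dd y\ge0.
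\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is immediate. For continuous kernels, (ii) follows from Schur's
theorem on entrywise products and the exponential series. In general,
convolve each $K_j$ with $\rho_\varepsilon(x)\rho_\varepsilon(y)$, where
$\rho_\varepsilon$ is a mollifier. The resulting kernels are continuous and
$\succeq0$. Their product converges to $K_1\cdots K_n$ in $L^1_{\rm loc}$,
by H\"older's inequality and, for the factors with $r_j=\infty$, dominated
convergence. Part (iii) follows from the identity
$\iint\widetilde K\,\varphi\otimes\overline\varphi
=\iint K\,\wh\varphi\otimes\overline{\wh\varphi}$ for Schwartz functions.
For (iv) take $\varphi(x)=\sin z\cdot x$.
\end{proof}

The L\'evy structure of $m$ enters through the next lemma.

\begin{lemma}\label{lem:levy}
For every $t>0$,
\begin{equation*}
 \wh{h_t}(\xi+\eta)\wh{h_t}(\xi-\eta)\succeq0
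 \qquad\text{and}\qquad \wh G(\xi+\eta)\wh G(\xi-\eta)\succeq0.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\psi$ be any continuous function of the form \eqref{eq:L1}. The
parallelogram law and the identity $\cos(a+b)+\cos(a-b)=2\cos a\cos b$ give
\begin{gather*}
 \psi(\xi+\eta)+\psi(\xi-\eta)=2\psi(\xi)+2\psi(\eta)-2C(\xi,\eta),\\
 C(\xi,\eta)=\int(1-\cos z\cdot\xi)(1-\cos z\cdot\eta)\dd\nu(z).
\end{gather*}
The kernel $C$ is continuous and $C\succeq0$. Hence
\begin{equation*}
 e^{-\psi(\xi+\eta)}e^{-\psi(\xi-\eta)}
 =e^{-2\psi(\xi)}e^{-2\psi(\eta)}e^{2C(\xi,\eta)}\succeq0.
\end{equation*}
The first assertion is the case $\psi=tm$. The second is the case
$\psi=\log(1+m)$, which has the required form because
\begin{equation*}
 \log(1+m(\xi))=\int_0^\infty\bigl(1-e^{-tm(\xi)}\bigr)\frac{e^{-t}}t\dd t
 =\int_0^\infty\!\!\int(1-\cos z\cdot\xi)\,h_t(z)\frac{e^{-t}}t\dd z\dd t.
 \qedhere
\end{equation*}
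\end{proof}

Let $F$ and $f$ be real functions, both in $L^1$ or both in $L^2$. We say
that $F$ \emph{dominates} $f$, and write $F\succ f$, if
\begin{equation*}
 K_{F,f}(x,y):=F(x-y)f(x+y)\succeq0.
\end{equation*}
Heuristically, $F$ is then more concentrated than $f$. The relation is
unaffected by translating $f$, and by multiplying either function by a
positive constant. We do not claim that it is reflexive or transitive. The
change of variables $(x,y)\mapsto(x-y,x+y)$ gives
\begin{equation}\label{eq:fourier}
 \widetilde K_{F,f}(2\xi,2\eta)=2^{-N}\wh F(\xi+\eta)\wh f(\xi-\eta).
\end{equation}

\begin{lemma}\label{lem:dom}
\begin{enumerate}
\item[(i)] $F\succ f$ if and only if $\wh F(\xi+\eta)\wh f(\xi-\eta)\succeq0$.
\item[(ii)] If $F\succ f$, then $h_t*F\succ h_t*f$ and $G*F\succ G*f$.
\item[(iii)] If $F\succ f$ and $F,f\in L^p$, then $F^p\succ f^p$.
\item[(iv)] If $f\ge0$ is integrable, then $h_t\succ h_t*f$.
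\item[(v)] Let $a,W\in C_0$ have integrable Fourier transforms with
$\wh W\ge|\wh a|$. If $F\succ f$, then $e^{tW}F\succ e^{ta}f$ for $t>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{eq:fourier} and Lemma~\ref{lem:psd}(iii). Part
(ii) follows from (i), Lemma~\ref{lem:levy} and Lemma~\ref{lem:psd}(ii). For
(iii) note that $K_{F^p,f^p}=(K_{F,f})^p$ and that $p$ is an integer. If
$f\ge0$, then $\wh f(\xi-\eta)\succeq0$, and multiplying by the first kernel
of Lemma~\ref{lem:levy} proves (iv).

For (v), write $\wh a=|\wh a|e^{2i\theta}$ with $\theta$ real and
measurable. Since $a$ and $W$ are real, Fourier inversion gives
\begin{align*}
 (2\pi)^N\bigl(W(x-y)+a(x+y)\bigr)
 ={}&\int\bigl(\wh W(k)-|\wh a(k)|\bigr)\cos k\cdot(x-y)\dd k\\
 &+2\int|\wh a(k)|\cos\bigl(k\cdot x+\theta(k)\bigr)
   \cos\bigl(k\cdot y+\theta(k)\bigr)\dd k.
\end{align*}
Both terms are $\succeq0$. Hence $e^{tW(x-y)}e^{ta(x+y)}\succeq0$, and we
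multiply $K_{F,f}$ by this bounded kernel.
\end{proof}

\section{Construction of a dominating solution}\label{sec:upper}

Fix two positive solutions $Q_1,Q_2$, and let
\begin{equation*}
 \mathcal K=\{u\in H:\ u\ge0,\ u\succ Q_1,\ u\succ Q_2\}.
\end{equation*}
If $u\ge0$ lies in $L^2\cap L^{p+1}$, then $u^p\in L^1\cap L^{(p+1)/p}$ and
$G*u^p\in L^1\cap H$. Since $G*Q_i^p=Q_i$, Lemma~\ref{lem:dom}(ii),(iii)
shows that, for such $u$,
\begin{equation}\label{eq:invariance}
 u\succ Q_1\ \text{ and }\ u\succ Q_2\quad\Longrightarrow\quad G*u^p\in\mathcal K.
\end{equation}

\begin{lemma}\label{lem:barrier}
The cone $\mathcal K$ contains a nonzero function.
\end{lemma}
\begin{proof}
Let $a_i=Q_i^{p-1}$. By Lemma~\ref{lem:solutions}(i), $\wh{a_i}\in L^1$.
Define a real function $W\in C_0$ by $\wh W=|\wh{a_1}|+|\wh{a_2}|$, and put
\begin{equation*}
 b_n=\bigl(e^{W/n}e^{-L/n}\bigr)^{n-1}e^{W/n}h_{1/n},\qquad
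 q_{i,n}=\bigl(e^{a_i/n}e^{-L/n}\bigr)^nQ_i.
\end{equation*}
By Lemma~\ref{lem:dom}(iv), $h_{1/n}\succ e^{-L/n}Q_i$. Applying parts (v)
and (ii) of that lemma alternately gives $b_n\succ q_{i,n}$. The operators
involved preserve positivity, so
\begin{equation*}
 e^{-\|W\|_\infty}h_1\le b_n\le e^{\|W\|_\infty}h_1.
\end{equation*}
Hence a subsequence of $b_n$ converges weakly in $L^2$ to a nonzero
function $b\ge0$ in $L^1\cap L^\infty$. Since $(L-a_i)Q_i=-Q_i$, the Trotter
product formula gives $q_{i,n}\to e^{-(L-a_i)}Q_i=eQ_i$ strongly in $L^2$.
Thus $K_{b_n,q_{i,n}}\rightharpoonup eK_{b,Q_i}$ in $L^2$ along the
subsequence, and $b\succ Q_i$ for $i=1,2$. By \eqref{eq:invariance},
$G*b^p\in\mathcal K$.
\end{proof}

\begin{lemma}\label{lem:upper}
There is a positive solution $U$ with $U\succ Q_1$ and $U\succ Q_2$.
\end{lemma}
\begin{proof}
\emph{Step 1. Compactness.}
Let $u\in\mathcal K$. We apply \eqref{eq:cos} to the integrable kernel
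$(K_{u,Q_1})^2\succeq0$ and obtain
\begin{equation*}
 \int u^2(1-\cos z\cdot x)\dd x
 \le\frac{\|u\|_2^2}{\|Q_1\|_2^2}\int Q_1^2(1-\cos z\cdot x)\dd x.
\end{equation*}
Averaging in $z$ against a Gaussian replaces $\cos z\cdot x$ by
$e^{-\varepsilon|x|^2}$. If $\|u\|_H\le1$, the right side then tends to zero
with $\varepsilon$, uniformly in $u$. Hence the $L^2$ tails of the functions
in $\mathcal K_1=\{u\in\mathcal K:\|u\|_H\le1\}$ are uniformly small. By
Lemmas~\ref{lem:kernel}(ii) and~\ref{lem:psd}(i), $\mathcal K_1$ is compact
in $L^2$, and by interpolation it is compact in $L^{p+1}$. By
Lemma~\ref{lem:barrier}, $J$ therefore attains its maximum over
$\mathcal K\setminus\{0\}$ at some function $u$.

\emph{Step 2. The maximizer solves the equation.}
Let $v=G*u^p$, which lies in $\mathcal K$ by \eqref{eq:invariance}. Since
$\langle v,\psi\rangle_H=\int u^p\psi\dd x$ for $\psi\in H$,
\begin{equation*}
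 \|v\|_H^2\le\|u\|_{p+1}^p\|v\|_{p+1},\qquad
 \|u\|_{p+1}^{p+1}=\langle v,u\rangle_H\le\|v\|_H\|u\|_H.
\end{equation*}
Consequently $J(v)\ge\|v\|_H/\|u\|_{p+1}^p\ge J(u)$. By maximality of $u$,
equality holds in the Cauchy--Schwarz inequality above, so $v=cu$ with
$c>0$. Then $U=c^{-1/(p-1)}u$ is a positive solution in $\mathcal K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{lemma}\label{lem:rigid}
Let $U$ and $u$ be positive solutions with $U\succ u$. Then $U$ is even,
$\wh U>0$, and $u=U(\cdot-x_0)$ for some $x_0\in\R^N$.
\end{lemma}
\begin{proof}
\emph{Step 1. Positivity of $\wh U$.}
By Lemma~\ref{lem:dom}(i),(iii), the continuous kernels
\begin{equation*}
 k(\xi,\eta)=\wh U(\xi+\eta)\wh u(\xi-\eta),\qquad
 k_p(\xi,\eta)=\wh{U^p}(\xi+\eta)\wh{u^p}(\xi-\eta)
\end{equation*}
are $\succeq0$. Since $k(\xi,\xi)=\wh U(2\xi)\wh u(0)$ and $\wh u(0)>0$, we
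have $\wh U\ge0$. As $U$ is real, it is even. Moreover $\wh U>0$ near the
origin, and $(1+m)\wh U$ is a positive multiple of the $p$-fold convolution
of $\wh U$. So positivity of $\wh U$ on a ball $B_r$ implies positivity on
$B_{pr}$, and $\wh U>0$ everywhere.

\emph{Step 2. The moduli of the Fourier transforms agree.}
For $v\in\{U,u\}$ let $w_v=\wh v\,\overline{\wh{v^p}}=(1+m)|\wh v|^2$. This
function is even, nonnegative and integrable. Put
\begin{equation*}
 \rho_v(z)=\frac{\int w_v(\xi)\cos z\cdot\xi\dd\xi}{\int w_v\dd\xi}.
\end{equation*}
The kernel $k\overline{k_p}=w_U(\xi+\eta)w_u(\xi-\eta)$ is integrable and
$\succeq0$. By \eqref{eq:cos},
\begin{equation*}
 \rho_u(z)\ge\rho_U(z)\qquad\text{for all }z\in\R^N.
\end{equation*}
On the other hand,
\begin{equation*}
 \int G\rho_v\dd z=\frac{\int\wh Gw_v\dd\xi}{\int w_v\dd\xi}
 =\frac{\|v\|_2^2}{\|v\|_H^2},
\end{equation*}
and by \eqref{eq:poh} this number is the same for $v=U$ and $v=u$. Since
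$G>0$ and $\rho_u,\rho_U$ are continuous, $\rho_u=\rho_U$. Hence $w_u$ is a
multiple of $w_U$, that is, $|\wh u|=c\,\wh U$ for some $c>0$.

\emph{Step 3. The phase is linear.}
Write $\wh u=c\chi\wh U$, where $\chi$ is continuous, $|\chi|=1$ and
$\chi(0)=1$. Since $k\succeq0$, there are vectors $e_\xi$ in a complex Hilbert
space with $k(\xi,\eta)=(e_\xi,e_\eta)$, the product being linear in its
first argument. We have
\begin{equation*}
 k(\xi,\xi)=k(-\xi,-\xi)=c\,\wh U(0)\wh U(2\xi),\qquad
 k(\xi,-\xi)=\chi(2\xi)k(\xi,\xi).
\end{equation*}
So equality holds in the Cauchy--Schwarz inequality, and
$e_\xi=\chi(2\xi)e_{-\xi}$. Therefore $k(\xi,\eta)=\chi(2\xi)k(-\xi,\eta)$.
Dividing by $c\,\wh U(\xi+\eta)\wh U(\xi-\eta)>0$ gives
\begin{equation*}
 \chi(\xi-\eta)=\chi(2\xi)\chi(-\xi-\eta)\qquad(\xi,\eta\in\R^N).
\end{equation*}
Thus $\chi$ is a continuous character of $\R^N$, so
$\chi(\xi)=e^{-ix_0\cdot\xi}$ and $u=cU(\cdot-x_0)$. Both functions solve
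\eqref{eq:main}, hence $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q_1$ be a ground state, which exists by Lemma~\ref{lem:ground}, and let
$Q_2$ be any positive solution. By Lemmas~\ref{lem:upper} and~\ref{lem:rigid},
both are translates of an even solution $U$ with $\wh U>0$. Since $Q_1$ has
at most one even translate, $Q=U$ does not depend on $Q_2$.
\end{proof}

The proof shows that $Q$ dominates a translate of itself, and therefore
\begin{equation}\label{eq:self}
 Q\succ Q.
\end{equation}

\section{Nondegeneracy}\label{sec:nondeg}

Since $Q$ and $m$ are even, $L_Q$ preserves parity under $x\mapsto-x$. For
odd functions we use only $\wh Q>0$. For even functions we linearize the
argument of Section~\ref{sec:proof}.

\begin{lemma}\label{lem:odd}
Every odd $\phi\in\ker L_Q$ is a linear combination of
$\partial_1Q,\dots,\partial_NQ$.
\end{lemma}
\begin{proof}
Since $\phi=pG*(Q^{p-1}\phi)\in L^1$, we can write $\wh\phi=ig\wh Q$ with $g$
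real, odd and continuous. On the subspace $\{\xi_0+\dots+\xi_p=0\}$ of
$(\R^N)^{p+1}$ consider the measure
\begin{equation*}
 \dd\pi=(2\pi)^{-Np}\,\wh Q(\xi_0)\cdots\wh Q(\xi_p)\dd\xi_1\cdots\dd\xi_p.
\end{equation*}
It is invariant under permutations of the $\xi_j$. By the equation for $Q$,
its marginal in $\xi_0$ is $(2\pi)^{-N}(1+m)\wh Q^2$. Hence
\begin{equation*}
 \|\phi\|_H^2=\int g(\xi_0)^2\dd\pi,\qquad
 \int Q^{p-1}\phi^2\dd x=-\int g(\xi_0)g(\xi_1)\dd\pi,
\end{equation*}
and therefore
\begin{equation*}
 0=\langle\phi,L_Q\phi\rangle
 =\frac1{p+1}\int\bigl(g(\xi_0)+\dots+g(\xi_p)\bigr)^2\dd\pi.
\end{equation*}
As $\pi$ has a positive density, the sum vanishes on the whole subspace.
Taking $\xi_j=0$ for $j\ge3$ gives $g(\xi_1+\xi_2)=g(\xi_1)+g(\xi_2)$. So $g$
is linear, which is the claim.
\end{proof}

For even $\phi\in L^2$ define $X_\phi=K_{\phi,Q}-K_{Q,\phi}$. This kernel
depends linearly and continuously on $\phi$ in $L^2$, and $X_Q=0$. Let
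\begin{equation*}
 T\phi=G*(Q^{p-1}\phi).
\end{equation*}

\begin{lemma}\label{lem:even}
Let $\phi\in L^2$ be even with $X_\phi\succeq0$.
\begin{enumerate}
\item[(i)] $X_{T\phi}\succeq0$.
\item[(ii)] If $\phi\in\ker L_Q$, then $\phi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{eq:self} and Lemma~\ref{lem:psd}(ii),
\begin{equation*}
 K_{Q^{p-1}\phi,\,Q^p}-K_{Q^p,\,Q^{p-1}\phi}=(K_{Q,Q})^{p-1}X_\phi\succeq0.
\end{equation*}
Pass to the Fourier side by \eqref{eq:fourier} and multiply by
$\wh G(\xi+\eta)\wh G(\xi-\eta)$. Since $G*Q^p=Q$, the result is
$\widetilde X_{T\phi}(2\xi,2\eta)$, and it is $\succeq0$ by
Lemma~\ref{lem:levy}.

(ii) Put $w=\wh Q\,\wh{Q^p}$ and $\omega=\wh\phi\,\wh{Q^p}$. These functions
are real, even and integrable. Multiplying $\widetilde X_\phi(2\xi,2\eta)$ by
$\wh{Q^p}(\xi+\eta)\wh{Q^p}(\xi-\eta)\succeq0$ gives
\begin{equation*}
 \omega(\xi+\eta)w(\xi-\eta)-w(\xi+\eta)\omega(\xi-\eta)\succeq0.
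\end{equation*}
By \eqref{eq:cos}, for every $z$,
\begin{equation*}
 \int\omega\dd\xi\int w\cos z\cdot\xi\dd\xi
 \ge\int w\dd\xi\int\omega\cos z\cdot\xi\dd\xi.
\end{equation*}
By Lemma~\ref{lem:solutions}(ii),
\begin{equation*}
 \int\omega\dd\xi=(2\pi)^N\langle\phi,Q^p\rangle=0,\qquad
 \int\wh G\,\omega\dd\xi=(2\pi)^N\langle\phi,Q\rangle=0.
\end{equation*}
The first identity shows that the continuous function
$z\mapsto\int\omega\cos z\cdot\xi\dd\xi$ is nonpositive. The second shows
that its integral against $G>0$ is zero. Hence $\omega=0$, and $\phi=0$
because $\wh{Q^p}=(1+m)\wh Q>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondeg}]
By Theorem~\ref{thm:main}, $Q$ is a ground state, so its Morse index is one.
In view of Lemmas~\ref{lem:solutions}(ii) and~\ref{lem:odd}, it remains to
exclude even elements of the kernel.

We have $\langle T\phi,\psi\rangle_H=\int Q^{p-1}\phi\psi\dd x$, so $T$ is
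self-adjoint and nonnegative on $H$, and $TQ=Q$. By \eqref{eq:second},
$0\le pT\le1$ on the orthogonal complement of $Q$ in $H$. On that
complement $(pT)^n$ converges strongly, by the spectral theorem, to the
$H$-orthogonal projection $\Pi$ onto $\ker(1-pT)=\ker L_Q$.

For $k\in\R^N$ let $\phi_k=Q\cos k\cdot x-c_kQ\in H$, with $c_k$ chosen so
that $\langle\phi_k,Q\rangle_H=0$. Then
\begin{equation*}
 X_{\phi_k}(x,y)=2\sin(k\cdot x)\sin(k\cdot y)\,K_{Q,Q}(x,y)\succeq0.
\end{equation*}
By Lemma~\ref{lem:even}(i) and Lemma~\ref{lem:psd}(i), the even function
$\Pi\phi_k$ satisfies $X_{\Pi\phi_k}\succeq0$. By Lemma~\ref{lem:even}(ii),
$\Pi\phi_k=0$. Thus every $\psi\in\ker L_Q$ satisfies
\begin{equation*}
 0=\langle\psi,\phi_k\rangle_H=p\int Q^p\psi\cos k\cdot x\dd x
 \qquad\text{for all }k\in\R^N,
\end{equation*}
where we used $\langle\psi,Q^p\rangle=0$. If $\psi$ is even, this forces
$\psi=0$.
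\end{proof}

\section{Real exponents in the plane}\label{sec:real}

In this section $L=|D_x|^{2s_1}+|D_y|^{2s_2}$, and $p$ is a real number
satisfying \eqref{eq:P}. Let $\mathcal S_p$ be the set of positive solutions
which are even in $x$ and in $y$ and have Morse index one. We identify a
point $(r,\rho)$ of the quadrant $\Omega=(0,\infty)^2$ with the rectangle
$R=[-r,r]\times[-\rho,\rho]$, and we put $R_0=[-1,1]^2$.

For a positive solution $Q$ let $a=Q^{p-1}$, and let
$Bv=a^{1/2}G*(a^{1/2}v)$. This is a compact nonnegative operator on $L^2$.
By the Birman--Schwinger principle, the Morse index is the number of
eigenvalues of $pB$ greater than $1$, and $\phi\mapsto a^{1/2}\phi$ maps
$\ker L_Q$ onto $\ker(1-pB)$. The kernel of $B$ is positive and $B$ fixes
$a^{1/2}Q>0$. By the Perron--Frobenius theorem, $1$ is the largest
eigenvalue of $B$ and is simple. Equivalently,
\begin{equation}\label{eq:Lminus}
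 L+1-a\ge0,\qquad\ker(L+1-a)=\operatorname{span}\{Q\}.
\end{equation}

We have $h_t(x,y)=h_t^1(x)h_t^2(y)$. Each factor is a mixture of centered
Gaussians, hence even, positive and strictly decreasing on $(0,\infty)$. On
functions with parities $\epsilon=(\epsilon_1,\epsilon_2)\in\{+,-\}^2$,
restricted to $\Omega$, convolution with $G$ has the kernel
\begin{equation*}
 G^\epsilon(z,z')=\int_0^\infty e^{-t}\prod_{j=1}^2
 \bigl(h_t^j(z_j-z_j')+\epsilon_jh_t^j(z_j+z_j')\bigr)\dd t>0.
\end{equation*}
We denote the corresponding part of $B$ by $B^\epsilon$.

\begin{lemma}\label{lem:sectors}
Let $Q\in\mathcal S_p$. The part of $\ker L_Q$ with parities other than
$(+,+)$ is spanned by $Q_x$ and $Q_y$. Moreover
\begin{equation}\label{eq:mixture}
 a=\int_\Omega\1_R\dd\mu(R),
\end{equation}
where $\mu$ is a finite measure with an almost everywhere positive density.
\end{lemma}
\begin{proof}
The only eigenvalue of $pB$ above $1$ is $p$, and it has parity $(+,+)$.
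Hence $\|pB^{-+}\|\le1$, and the norm is attained at $a^{1/2}Q_x$. By the
Perron--Frobenius theorem this eigenvalue is simple and $Q_x$ has a strict
sign in $\Omega$. As $Q$ is positive and decays, $Q_x<0$ there. The same
holds for $Q_y$. Since $G^{--}<G^{-+}$ and $B$ is compact,
$\|pB^{--}\|<1$. This proves the first assertion.

Differentiating $Q=G*Q^p$ gives $Q_{xy}=G*(paQ_{xy}+g)$, where the function
$g=p(p-1)Q^{p-2}Q_xQ_y\in L^2$ is positive in $\Omega$. Summing the Neumann
series of $pB^{--}$ shows that $Q_{xy}>0$ almost everywhere in $\Omega$. As
$p\ge2$,
\begin{equation*}
 a_{xy}=(p-1)Q^{p-2}Q_{xy}+(p-1)(p-2)Q^{p-3}Q_xQ_y>0
 \quad\text{a.e. in }\Omega.
\end{equation*}
Since $a\in C_0$, we have $a(x,y)=\int_{|x|}^\infty\int_{|y|}^\infty a_{xy}$,
which is \eqref{eq:mixture}.
\end{proof}

The following correlation inequality is proved in Appendix~\ref{app:corr}.

\begin{lemma}\label{lem:corr}
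Let $Q\in\mathcal S_p$, $P_t=e^{-tL_Q}$ and $g_n=e^{-n(L+1-a)}\1_{R_0}$. For
all $n,t>0$ and all $R,R'\in\Omega$, the function $g=g_n$ satisfies
\begin{equation}\label{eq:corr}
 \langle g\1_R,P_t(g\1_{R'})\rangle\,\langle g,P_tg\rangle
 \ge\langle g\1_R,P_tg\rangle\,\langle g,P_t(g\1_{R'})\rangle.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:real-nondeg}
If $Q\in\mathcal S_p$, then $\ker L_Q=\operatorname{span}\{Q_x,Q_y\}$.
\end{lemma}
\begin{proof}
By \eqref{eq:Lminus}, $g_n$ converges in $L^2$ to a positive multiple of $Q$.
So \eqref{eq:corr} holds with $g=Q$. Let $-\kappa$ be the negative eigenvalue
of $L_Q$, let $\psi$ be its normalized eigenfunction, and let $\Pi$ now be
the $L^2$-orthogonal projection onto $\ker L_Q$. Then
\begin{equation*}
 P_tv=e^{\kappa t}\langle v,\psi\rangle\psi+\Pi v+o(1)
 \quad\text{in }L^2\text{ as }t\to\infty.
\end{equation*}
We have $\langle Q,\psi\rangle\ne0$ because $\langle Q,L_QQ\rangle<0$, and
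$\Pi Q=\Pi(Q^p)=0$ by Lemma~\ref{lem:solutions}(ii). In \eqref{eq:corr} the
terms of order $e^{2\kappa t}$ cancel. Dividing by $e^{\kappa t}$ and letting
$t\to\infty$ gives
\begin{equation*}
 \langle\Pi(Q\1_R),\Pi(Q\1_{R'})\rangle\ge0\qquad(R,R'\in\Omega).
\end{equation*}
This function of $(R,R')$ is continuous. By \eqref{eq:mixture}, its integral
against $\mu\otimes\mu$ is $\|\Pi(Q^p)\|_2^2=0$, so it vanishes identically.
Taking $R=R'$ shows that $\int_RQ\phi=0$ for all $R\in\Omega$ and all
$\phi\in\ker L_Q$. If $\phi$ has parity $(+,+)$, it follows that $\phi=0$.
The other parities are covered by Lemma~\ref{lem:sectors}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
\emph{Step 1. Every ground state has a translate in $\mathcal S_p$.}
Let $J_*=\max J$. By duality,
$\langle f,G*f\rangle\le J_*^2\|f\|_{(p+1)/p}^2$, with equality for $f=Q^p$
if $Q$ is a ground state. For $y\ne0$, the function $G(\cdot,y)$ is even and
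strictly decreasing on $(0,\infty)$. Rearrange $f=Q^p$ in the variable $x$.
By maximality, equality holds in Riesz's rearrangement inequality for the
functions $f(\cdot,y)$, $G(\cdot,y-y')$, $f(\cdot,y')$, for almost all
$(y,y')$. By the strict form of that inequality \cite[Theorem~3.9]{LL},
$f(\cdot,y)$ and $f(\cdot,y')$ are symmetric decreasing about a common
point. These functions are positive and decay, so their centers are unique
and hence almost all equal. Thus $Q$ is even in $x$ after a translation, and
likewise in $y$. By Lemmas~\ref{lem:ground} and~\ref{lem:real-nondeg}, it
remains to show that $\mathcal S_p$ has at most one element.

\emph{Step 2. Local continuation.}
Fix $p_1$ satisfying \eqref{eq:P}. Then every $p\in[2,p_1]$ satisfies it.
Let $Y$ be the space of functions in $L^2\cap C_0$ of parity $(+,+)$. The
map $(p,u)\mapsto u-G*u_+^p$ is $C^1$ from $(1,\infty)\times Y$ to $Y$, and
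its nontrivial zeros are positive solutions. At $Q\in\mathcal S_p$ its
derivative in $u$ is $v\mapsto v-pG*(av)$. The operator $v\mapsto G*(av)$ is
compact on $Y$, as one sees by approximating $G$ in $L^1$ and $a$ uniformly
by test functions. By Lemma~\ref{lem:real-nondeg} the derivative is
injective, hence invertible. So a locally unique $C^1$ branch of solutions
passes through $(p,Q)$.

The branch stays locally in $\mathcal S_p$. Indeed, $pB$ varies continuously
in norm. At the initial point its eigenvalues in $[1,\infty)$ are $p,1,1$,
and the fourth eigenvalue is less than $1$. The latter property persists,
and $p,1,1$ are eigenvalues for every positive solution.

\emph{Step 3. Global continuation.}
Follow the branch through some element of $\mathcal S_{p_1}$ as $p$
decreases, and let
\begin{equation*}
 S(p)=\frac12\|Q\|_H^2-\frac1{p+1}\int Q^{p+1}
 =\frac{p-1}{2(p+1)}\int Q^{p+1}.
\end{equation*}
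The equation gives $\|Q\|_\infty\ge1$. The iteration in Step~1 of the proof
of Lemma~\ref{lem:solutions} gives $\|Q\|_\infty\le C(1+S)^C$ with $C$
uniform in $p\in[2,p_1]$. Since $Q$ is a critical point,
\begin{equation*}
 -S'(p)=\frac1{p+1}\int Q^{p+1}\log Q-\frac1{(p+1)^2}\int Q^{p+1}
 \le CS\log(2+S).
\end{equation*}
By Gronwall's inequality the branch is bounded in $H\cap L^\infty$. It is
uniformly equicontinuous because $Q=G*Q^p$ and $G\in L^1$. It also decays
uniformly. Indeed, if $Q(x,y)\ge\varepsilon$, then monotonicity and
equicontinuity give $Q\ge\varepsilon/2$ on
$[0,|x|]\times[0,\delta(\varepsilon)]$, which bounds $|x|$, and the same
argument bounds $|y|$.

Thus every sequence on the branch has a subsequence converging in $C_0$.
Along it $Q^p=aQ$ converges in $L^2$, because $Q$ is bounded in $L^2$ and
$a$ is uniformly small at infinity. So the convergence holds in $Y$. The
limit is a positive solution, and it has Morse index one by continuity of
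the eigenvalues of $pB$. Together with Step~2, this shows that the branch
extends to all of $[2,p_1]$.

Any two such branches meet at $p=2$ by Theorem~\ref{thm:main}. The set of
$p$ where they agree is closed, and it is open by local uniqueness. Hence
they agree at $p_1$.
\end{proof}

\section{Extensions of the method}\label{sec:further}

Besides regularity and compactness, Theorem~\ref{thm:main} uses three facts.
The nonlinearity preserves domination, the resolvent preserves domination,
and all solutions share the value \eqref{eq:poh} of a quantity which is
strictly monotone under domination. We list some problems in which one of
these facts is missing. We do not solve any of them here.

(i) \emph{Noninteger exponents.} Entrywise noninteger powers do not preserve
positive semidefinite matrices of arbitrary size \cite{FH}, so the proof of
Lemma~\ref{lem:dom}(iii) does not extend. We do not know whether
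Theorem~\ref{thm:main} holds for all real subcritical $p>1$. In
Theorem~\ref{thm:real}, the condition $p\ge2$ is needed for
\eqref{eq:mixture}, and that theorem does not exclude positive solutions of
higher Morse index.

(ii) \emph{Inhomogeneous symbols.} Lemma~\ref{lem:levy} does not depend on
the homogeneity of $m$. For operators with several orders in the same
variable, as in \cite[Section~8]{JZZ} and \cite{SZZ}, what is needed is a
substitute for \eqref{eq:poh} in Step~2 of Lemma~\ref{lem:rigid}.

(iii) \emph{The critical equation.} For $Lu=u^p$ with $(p-1)d=p+1$ and
integer $p$, it is natural to conjecture uniqueness up to translations and
dilations. An example is $L=|D_x|+|D_y|$ with $p=3$. The Pohozaev identity
no longer fixes the scale, so Lemma~\ref{lem:rigid} would have to be
replaced.

\appendix
\section{A correlation inequality for stable processes}\label{app:corr}

\begin{lemma}\label{lem:1d}
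Let $0<s\le1$, and let $X_t$ be the process on $\R$ generated by $-|D|^{2s}$,
with $X_0$ uniform on $[-1,1]$. Let $E_i=\{|X_{t_i}|\le r_i\}$, $i=1,2$, with
$r_i>0$, and let $E$ be a finite intersection of events of the same form.
Then
\begin{equation*}
 \mathbb P(E\cap E_1\cap E_2)\,\mathbb P(E)
 \ge\mathbb P(E\cap E_1)\,\mathbb P(E\cap E_2).
\end{equation*}
\end{lemma}
\begin{proof}
Consider nonzero bounded integrable functions $f\ge0$ which are even and
nonincreasing on $(0,\infty)$. This class is stable under multiplication by
$\1_{[-r,r]}$ and under convolution with symmetric decreasing probability
densities. Let $M_f(r)=\int_0^rf$, and write $g\trianglerighteq f$ if
$M_g/M_f$ is nonincreasing on $(0,\infty)$. Clearly
$f\1_{[-r,r]}\trianglerighteq f$, and the relation is preserved when both
functions are multiplied by $\1_{[-r,r]}$.

\emph{Step 1. The semigroup preserves $\trianglerighteq$.}
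Since $e^{-t|D|^{2s}}=\lim_n(1+\frac tn|D|^{2s})^{-n}$ strongly in $L^2$, it
suffices to treat the kernel $k$ of $(1+\varepsilon|D|^{2s})^{-1}$. As
$1/(1+\varepsilon\tau^s)$ is a Stieltjes function \cite[Chapter~7]{SSV}, $k$
is a positive mixture of the kernels $e^{-\beta|x|}$, $\beta>0$. The function
$M_f$ is odd and $M_{k*f}=k*M_f$, so
\begin{equation*}
 M_{k*f}(r)=\int_0^\infty\gamma(r,\rho)M_f(\rho)\dd\rho,\qquad
 \gamma(r,\rho)=k(r-\rho)-k(r+\rho).
\end{equation*}
Here $\gamma$ is a positive mixture of the functions
$e^{-\beta\max\{r,\rho\}}\sinh(\beta\min\{r,\rho\})$. Hence
$\gamma(r,\rho)/r$ increases in $r$ for $r<\rho$, and $\gamma(r,\rho)$
decreases in $r$ for $r>\rho$. Moreover $M_{k*f}(r)/r$ is nonincreasing and
$M_{k*f}(r)$ is increasing. So $\gamma(r,\rho)/M_{k*f}(r)$ increases for
$r<\rho$ and decreases for $r>\rho$. Consider the probability measures
\begin{equation*}
 \dd\pi_r(\rho)=\frac{\gamma(r,\rho)M_f(\rho)}{M_{k*f}(r)}\dd\rho
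 \quad\text{on }(0,\infty).
\end{equation*}
For each $c>0$, $\pi_r((c,\infty))$ increases in $r\le c$, and
$\pi_r((0,c))$ decreases in $r\ge c$. Thus $\pi_r((c,\infty))$ increases for
all $r$. If $\theta=M_g/M_f$ is nonincreasing, it follows that
$M_{k*g}(r)/M_{k*f}(r)=\int\theta\dd\pi_r$ is nonincreasing.

\emph{Step 2. Conclusion.}
Assume $t_1\le t_2$. Let $f$ be the density of $X_{t_2}$ on the event that
the constraints in $E$ up to time $t_2$ hold. Let $g$ be the same density
with the constraint $E_1$ added. By Step~1, $g\trianglerighteq f$. The
conditional probability of the later constraints, given $X_{t_2}=x$, is even
and nonincreasing in $|x|$. So it equals
$\int\1_{[-\rho,\rho]}(x)\dd\sigma(\rho)$ almost everywhere, for a measure
$\sigma\ge0$ on $(0,\infty]$. With $\theta=M_g/M_f$ and
$\bar\rho=\min\{\rho,r_2\}$,
\begin{equation*}
 c:=\mathbb P(E_1\mid E\cap E_2)
 =\frac{\int\theta(\bar\rho)M_f(\bar\rho)\dd\sigma}{\int M_f(\bar\rho)\dd\sigma},
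 \qquad
 \mathbb P(E_1\mid E)=\frac{\int\theta(\rho)M_f(\rho)\dd\sigma}{\int M_f(\rho)\dd\sigma}.
\end{equation*}
Since $c\ge\theta(r_2)$, we have
$(\theta(\rho)-c)M_f(\rho)\le(\theta(\bar\rho)-c)M_f(\bar\rho)$ for every
$\rho$. Integrating against $\sigma$ gives $\mathbb P(E_1\mid E)\le c$, which
is the claim.
\end{proof}

We use the FKG theorem \cite{FKG} in the following form. Let $\pi$ be a
strictly positive probability on the subsets of a finite set, and suppose
that $\pi(S\cup\{i,j\})\pi(S)\ge\pi(S\cup\{i\})\pi(S\cup\{j\})$ for all $S$
and all distinct $i,j\notin S$. Then any two increasing functions of $S$
have nonnegative covariance.

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
Let $Z_\tau$ be the process generated by $-L$, with $Z_0$ uniform on $R_0$.
Its two coordinates are independent, so the inequality of Lemma~\ref{lem:1d}
also holds for events of the form $\{Z_\tau\in R\}$, $R\in\Omega$. Put
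\begin{equation*}
 F=\{Z_n\in R\},\qquad F'=\{Z_{n+t}\in R'\},\qquad E_0=\{Z_{2n+t}\in R_0\}.
\end{equation*}
Let $\beta(\tau)=p$ for $n\le\tau\le n+t$ and $\beta(\tau)=1$ otherwise. By
the Feynman--Kac formula, \eqref{eq:corr} says that $F$ and $F'$ are
positively correlated under the probability with density proportional to
\begin{equation*}
 \1_{E_0}\exp\int_0^{2n+t}\beta(\tau)a(Z_\tau)\dd\tau.
\end{equation*}
Approximate the integral by Riemann sums, and approximate $a$ uniformly by
finite positive combinations of functions $\1_{R_i}$, using
\eqref{eq:mixture}. By bounded convergence it suffices to treat densities
\begin{equation*}
 \1_{E_0}\prod_{i\in I}\bigl(1+c_i\1_{\{Z_{\tau_i}\in R_i\}}\bigr)
 =\sum_{S\subset I}\Bigl(\prod_{i\in S}c_i\Bigr)\1_{E_S},
\end{equation*}
where $I$ is finite, $c_i>0$ and
$E_S=E_0\cap\bigcap_{i\in S}\{Z_{\tau_i}\in R_i\}$. The corresponding
probability is $\sum_S\pi(S)\,\mathbb P(\,\cdot\mid E_S)$, with $\pi(S)$
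proportional to $\mathbb P(E_S)\prod_{i\in S}c_i>0$.

Lemma~\ref{lem:1d} now gives three facts: $\pi$ satisfies the FKG condition,
the functions $\mathbb P(F\mid E_S)$ and $\mathbb P(F'\mid E_S)$ increase
with $S$, and $F,F'$ are positively correlated given $E_S$. Hence
\begin{align*}
 \sum_S\pi(S)\,\mathbb P(F\cap F'\mid E_S)
 &\ge\sum_S\pi(S)\,\mathbb P(F\mid E_S)\,\mathbb P(F'\mid E_S)\\
 &\ge\sum_S\pi(S)\,\mathbb P(F\mid E_S)\cdot\sum_S\pi(S)\,\mathbb P(F'\mid E_S).
 \qedhere
\end{align*}
\end{proof}

\section{Proofs of the preliminary lemmas}\label{app:prelim}

By continuity and \eqref{eq:L2}, $m$ is comparable to $\sum_j|\xi_j|^{2s_j}$,
and $|\{m\le t\}|=ct^d$. In particular, with $s_*=\min_js_j$, we have
$H\subset H^{s_*}$, and convolution with $G$ maps $H^\sigma$ to
$H^{\sigma+2s_*}$.

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
(i) By the L\'evy--Khintchine theorem, $e^{-tm}$ is the Fourier transform of
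an even probability measure. It is integrable, so $h_t$ is bounded and
continuous with $h_t(0)>0$. By \eqref{eq:L2},
$h_t(x)=t^{-d}h_1(\delta_{1/t}x)$. Hence, for each $x$, $h_t(x)>0$ for large
$t$, and $G(x)>0$. Also $\|h_t\|_\rho\le Ct^{-d(1-1/\rho)}$, so $G\in L^\rho$
if $d(1-1/\rho)<1$. Young's inequality completes the proof.

(ii) Local compactness follows from $H\subset H^{s_*}$. Let $q>2$ and
$1/r=1/2-1/q$. If $d(1-2/q)<1$, then $r>2d$, so $(1+m)^{-1/2}\in L^r$. The
inequalities of Hausdorff--Young and H\"older give
\begin{equation}\label{eq:high}
 \bigl\|(\1_{\{m\ge\Lambda\}}\wh u)^\vee\bigr\|_q
 \le C\bigl\|\1_{\{m\ge\Lambda\}}(1+m)^{-1/2}\bigr\|_r\|u\|_H
 \qquad(\Lambda\ge0).
\end{equation}
The embedding is the case $\Lambda=0$. By \eqref{eq:P}, the condition on $q$
holds for $q=p+1$, and hence for slightly larger $q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solutions}]
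\emph{Step 1. Boundedness and decay.}
Since $u\in L^{p+1}$, the equation reads $u=G*u^p$. Suppose $u\in L^q$ with
$q\ge p+1$. By Lemma~\ref{lem:kernel}(i), $\|u\|_{q_1}\le C\|u\|_q^p$
whenever $0\le p/q-1/q_1<1/d$. As $(p-1)/q\le(p-1)/(p+1)<1/d$, each step
lowers $1/q$ by a fixed amount, and finitely many steps give
$u\in L^\infty$. Since $u\in L^2$ and $p\ge2$, we get $u^p\in L^1$ and then
$u\in L^1$. The convolution of $G\in L^1$ with a function in
$L^2\cap L^\infty$ lies in $C_0$, so $u\in C_0$. Finally $u>0$ because $G>0$.

\emph{Step 2. Derivatives.}
Lipschitz functions vanishing at zero act on $H^\sigma$ for
$0\le\sigma\le1$. Iterating $u=G*u^p$ therefore gives $u\in H^1$. Then
$v=\partial_ju$ satisfies $v=pG*(u^{p-1}v)$, so $L_uv=0$, and $v\in C_0$ as
in Step~1. Now $u^{p-1}$ is bounded and Lipschitz, hence a multiplier of
$H^\sigma$ for $0\le\sigma\le1$, and iteration gives $v\in H^1$. If $p$ is an
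integer, then $u\in H^\sigma$ for every $\sigma$, because
$H^\sigma\cap L^\infty$ is an algebra. Thus $\wh u\in L^1$.

\emph{Step 3. Dilations.}
For $1<\tau<2$ let $u_\tau=u\circ\delta_\tau$ and
$v_\tau=(u_\tau-u)/(\tau-1)$. By \eqref{eq:L2},
$Lu_\tau=\tau(u_\tau^p-u_\tau)$, so
\begin{equation*}
 (L+1)v_\tau=V_\tau v_\tau+u_\tau^p-u_\tau,\qquad
 V_\tau=p\int_0^1\bigl(u+\theta(u_\tau-u)\bigr)^{p-1}\dd\theta.
\end{equation*}
Outside a fixed ball $V_\tau\le1/2$. Inside that ball $V_\tau$ and $v_\tau$
are bounded uniformly in $\tau$. Testing with $v_\tau$ gives
$\|v_\tau\|_H^2\le\frac12\|v_\tau\|_2^2+C+C\|v_\tau\|_2$, so $v_\tau$ is
bounded in $H$. Letting $\tau\to1$ we obtain $\mathcal Du\in H$ and
$(L+1)\mathcal Du=pu^{p-1}\mathcal Du+u^p-u\in L^2$. This proves (ii).
Testing with $u$ and integrating by parts,
\begin{equation*}
 \int u^{p+1}-\int u^2=\langle\mathcal Du,L_uu\rangle
 =-(p-1)\int u^p\,\mathcal Du=\frac{(p-1)d}{p+1}\int u^{p+1}.
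\end{equation*}
Since $\int u^{p+1}=\|u\|_H^2$, this is \eqref{eq:poh}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ground}]
We have $J(|u|)\ge J(u)$, because
\begin{equation*}
 \|u\|_H^2=\|u\|_2^2+\lim_{t\to0^+}\frac1{2t}\iint|u(x)-u(y)|^2h_t(x-y)\dd x\dd y.
\end{equation*}
Let $u_j\ge0$ satisfy $\|u_j\|_H=1$ and $\|u_j\|_{p+1}\to J_*=\sup J$. By
\eqref{eq:high}, for a large fixed $\Lambda$ the functions
$v_j=(\1_{\{m<\Lambda\}}\wh{u_j})^\vee$ eventually satisfy
$\|v_j\|_{p+1}\ge J_*/2$. Since $\|v_j\|_2\le1$, after translations
$|v_j(0)|\ge c>0$. So a subsequence of $u_j$ converges weakly in $H$ and
almost everywhere to some $u\ne0$. With $\theta=\|u\|_H^2\in(0,1]$, the
Brezis--Lieb lemma \cite[Theorem~1.9]{LL} gives
\begin{equation*}
 J_*^{p+1}=\|u\|_{p+1}^{p+1}+\lim_j\|u_j-u\|_{p+1}^{p+1}
 \le J_*^{p+1}\bigl(\theta^{(p+1)/2}+(1-\theta)^{(p+1)/2}\bigr).
\end{equation*}
Hence $\theta=1$, $u$ is a maximizer, and a multiple of $u$ is a ground state.

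If $u$ is a complex maximizer, then so is $|u|$. After a common
normalization, $u=G*(|u|^{p-1}u)$ and $|u|=G*|u|^p$. As $G>0$, the phase of
$u$ is constant. Finally, \eqref{eq:second} is the second order condition for
a maximum of $J$ at $Q$. Together with $\langle Q,L_QQ\rangle<0$, it shows
that the Morse index is one.
\end{proof}

\end{document}
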